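# Non-uniform black strings exist, and static black branes have infinitely many moduli

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the non-uniform static vacuum black strings predicted by Gregory and Laflamme exist in every dimension $D\ge5$. For $p\ge3$ we prove that every sufficiently small smooth Herglotz solution of a Helmholtz equation on $\mathbb R^p$ gives an exact static vacuum black $p$-brane, asymptotic to the uniform brane in all directions. These branes form an infinite-dimensional family modulo isometry, and their horizon radius can have level sets of any compact topology. In Riemannian signature all these solutions are complete Ricci-flat metrics.

## 1. Introduction

Fix integers $n,p\ge1$ and put $D=n+p+3$. The Riemannian Schwarzschild–Tangherlini metric on $M=\mathbb R^2\times S^{n+1}$ is
$$g_0=f\,d\tau^2+f^{-1}dr^2+r^2g_{S^{n+1}},\qquad f=1-r^{-n},\quad r\ge1,\quad \tau\in\mathbb R/\tfrac{4\pi}{n}\mathbb Z .$$
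It is complete, real analytic, Ricci-flat and invariant under $G=O(2)\times O(n+2)$. It has bounded geometry, and $|\nabla^j\mathrm{Rm}|\lesssim r^{-n-2-j}$.

Let $Y$ be $\mathbb R^p$, or a circle if $p=1$. The *uniform brane* is $\bar g=g_0+|dy|^2$ on $M\times Y$. Norms and $\nabla$ refer to $\bar g$ unless stated otherwise, and $\langle y\rangle=(1+|y|^2)^{1/2}$.

**Definition.** A *static black brane* is a complete, real analytic, $G$-invariant, Ricci-flat metric $g$ on $M\times Y$ with $|\nabla^j(g-\bar g)|\le C_jr^{-n-j}$ for all $j\ge0$. When $p=1$ it is a *black string*.

This is the usual Riemannian description of a static black hole. By $O(2)$-invariance $g=V^2d\tau^2+\hat g$, and then $-V^2dt^2+\hat g$ solves the Lorentzian vacuum equations. In Cartesian coordinates $X$ on $\mathbb R^2$,
$$g=A\,|dX|^2+B\,(X\cdot dX)^2+2(X\cdot dX)\,\beta+g',$$
where $A,B,\beta,g'$ are tensors on $S^{n+1}\times Y$ depending analytically on $|X|^2$. The substitution $X_2=iT$ extends the spacetime across a bifurcate Killing horizon of surface gravity $n/2$.

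The horizon section $\mathcal H=\{r=1\}=S^{n+1}\times Y$ has metric $\varrho(y)^2g_{S^{n+1}}+\gamma$, with $\gamma$ a metric on $Y$. The brane is *non-uniform* if the horizon radius $\varrho$ is not constant.

### Previous results

Gregory and Laflamme [12] found that the uniform brane is unstable and has a static mode at a critical wavenumber. This led to the conjecture that non-uniform static solutions exist; see [14, 24] for the history. The evidence is of two kinds:

- formal expansions, beginning with Gubser [14];
- numerical solutions, by Wiseman [24], Sorkin [23] and Headrick–Kitchen–Wiseman [16] for strings, and by Dias–Santos–Way [7] for periodic lattices.

The rigorous results that I know concern linear theory or rigidity. Collingbourne [4] proved the mode instability for $D=5$. The static mode comes from the negative mode of $g_0$ found by Gross–Perry–Yaffe [13]; see also [3, 20]. Instability of $g_0$ in all dimensions is proved by Ozuch [19] and Delay [6]. Albertini–Platt [2] proved local uniqueness of the uniform string in a cavity when the circle is short. To my knowledge, existence of a non-uniform string or brane in the above sense has not been proved in any dimension.

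### New results

Let $L=\nabla^*\nabla-2\mathring R$ be the Lichnerowicz Laplacian of $g_0$. Section 2 shows that on invariant tensors it has exactly one negative eigenvalue $-k^2$, with normalized eigentensor $\phi$. The number $k$ is the Gregory–Laflamme wavenumber.

**Theorem A.** Let $p=1$ and $D\ge5$. For small $|\varepsilon|$ there are a smooth even function $\kappa(\varepsilon)$ with $\kappa(0)=k$, and black strings $g_\varepsilon$ over the circle of length $2\pi/\kappa(\varepsilon)$, such that
$$g_\varepsilon=\bar g+\varepsilon\cos(\kappa y)\,\phi+O(\varepsilon^2)\quad\text{in }C^5 .$$
For $\varepsilon\neq0$ the string is non-uniform, and its only Killing fields are those of $G$.

Products with flat factors give non-uniform branes for every $p$. The next theorem goes well beyond the conjectured periodic solutions. A *Herglotz wave* is a real function
$$w(y)=\int_{S^{p-1}}e^{iky\cdot\theta}a(\theta)\,d\theta,\qquad a\in C^\infty(S^{p-1}).$$
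It solves $\Delta w+k^2w=0$ and is $O(\langle y\rangle^{-(p-1)/2})$ by stationary phase.

**Theorem B.** Let $n\ge1$, $p\ge3$ and $Y=\mathbb R^p$.

1. For every Herglotz wave $w$ and all small $|\varepsilon|$ there is a static black brane $g_{\varepsilon w}$ with
$$|\nabla^j(g_{\varepsilon w}-\bar g-\varepsilon w\phi)|\le C_w\,\varepsilon^2\,r^{-n/2}\langle y\rangle^{-(p-1)/2},\qquad 0\le j\le 3D .$$
2. For every closed connected hypersurface $\Sigma\subset\mathbb R^p$, one of these branes has a regular component of $\{\varrho=1\}$ isotopic to $\Sigma$.
3. For every $q$, these branes include a smooth $q$-parameter family of pairwise non-isometric metrics, each with isometry group exactly $G$.

So static black hole uniqueness fails for branes by infinitely many parameters, even with the topology, the surface gravity and the limiting metric at infinity all fixed.

### Method

The strategy is that of Enciso and Peralta-Salas [8] for the Allen–Cahn equation. Small solutions are governed by the Helmholtz equation, whose decaying solutions are very flexible. A fixed point argument makes them exact, and structurally stable features survive. Here the Helmholtz equation appears as the $\phi$-component of the linearized Einstein equations.

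The main obstacle is that the Einstein nonlinearity is quasilinear and quadratic. The convolution estimate of [8] needs a source decaying faster than $|y|^{-p}$, while $w^2$ decays like $|y|^{1-p}$. The nonlinear Helmholtz theories of [10, 15, 17] do not reach quadratic terms for $p=3$ either.

We use the fact that three resonant frequencies form an equilateral triangle, and so are never parallel. Near resonance every product is therefore a null form in the sense of Klainerman. Null forms are controlled by a resolvent estimate for angular derivatives, of the type studied by Ruzhansky–Sugimoto [21].

## 2. The negative mode

Regard a symmetric 2-tensor on $M\times Y$ as a $y$-dependent section of the bundle $S^2(T^*M\oplus\mathbb R^p)$ over $M$. The Lichnerowicz Laplacian of $\bar g$ is then $\mathcal L=L-\Delta_y$. "Invariant" always means $G$-invariant.

On $M$ we have
$$\Delta r^{-a}=a(a-n)r^{-a-2}-a^2r^{-a-n-2}.\tag{1}$$
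Taking $a=n/2$ gives a positive supersolution of $-\Delta-n^2/(4r^2)$. With Kato's inequality this yields Hardy's inequality
$$\|T/r\|_{L^2(M)}\le\tfrac2n\|\nabla T\|_{L^2(M)}.\tag{2}$$
Let $\mathcal E$ be the space of invariant sections with $\nabla T,\,T/r\in L^2(M)$, normed by $\|\nabla T\|_2$. Smooth compactly supported sections are dense in it. Put
$$Q(T)=\int_M|\nabla T|^2-2\langle\mathring RT,T\rangle .$$

**Proposition 1.** There are $k>0$ and an invariant trace-free tensor $\phi$ on $M$, decaying exponentially with all its derivatives, such that:

(a) $L\phi=-k^2\phi$ and $\|\phi\|_2=1$;

(b) for some $c>0$, $Q(T)\ge c\|\nabla T\|_2^2$ whenever $T\in\mathcal E$ and $\int\langle T,\phi\rangle=0$;

(c) $\phi$ restricts to $c_0\,g_{S^{n+1}}$ on $\{r=1\}$, with $c_0\ne0$.

*Proof.* The trace-free part of $S^2T^*M$ is a parallel subbundle. Since $g_0$ is Ricci-flat, $\mathring R$ vanishes on its orthogonal complement, where $Q=\|\nabla T\|_2^2$. So we need only consider trace-free tensors on $M$.

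Put $N=n+1$ and $\mu=r^{-n-2}$. An invariant tensor is diagonal, with eigenvalues $a,b,c$ in the $\tau$, $r$ and sphere directions. We have
$$|\nabla T|^2=f(a_r^2+b_r^2+Nc_r^2)+\frac{f_r^2}{2f}(a-b)^2+\frac{2Nf}{r^2}(b-c)^2 .$$
The relevant sectional curvatures are $K_{\tau r}=nN\mu/2$ and $K_{\tau\theta}=K_{r\theta}=-n\mu/2$. Ricci-flatness gives
$$-2\langle\mathring RT,T\rangle=2\sum_{i<j}K_{ij}(T_{ii}-T_{jj})^2=nN\mu\big[(a-b)^2-(a-c)^2-(b-c)^2\big].$$
Write $(a,b,c)=(N\psi+\zeta,\,N\psi-\zeta,\,-2\psi)$, so that $|T|^2=2N(n+3)\psi^2+2\zeta^2$. Omitting a constant volume factor,
$$\begin{aligned}Q=\int_1^\infty\Big\{&2N(n+3)\big[f\psi_r^2-n(n+3)\mu\psi^2\big]+2f\zeta_r^2\\&+\Big(\frac{2f_r^2}{f}+2nN\mu\Big)\zeta^2+\frac{2Nf}{r^2}\big((n+3)\psi-\zeta\big)^2\Big\}\,r^{n+1}dr.\end{aligned}\tag{3}$$

*(a)* The smooth tensor with $\zeta=0$ and $\psi=r^{-n-3}$ has
$$Q=2N(n+3)^2\Big(\frac{n+4}{n+6}-\frac{n+2}{n+3}\Big)=-\frac{2nN(n+3)}{n+6}<0 .$$
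The curvature tends to zero, so the essential spectrum of $L$ lies in $[0,\infty)$. The bottom of the invariant spectrum is therefore an eigenvalue $-k^2<0$. Agmon's estimate and elliptic regularity give the exponential decay.

*(b)* With $s=r^{-n}$,
$$\int_1^\infty\big[f\psi_r^2-n(n+3)\mu\psi^2\big]r^{n+1}dr=n\int_0^1(1-s)\psi_s^2\,ds-(n+3)\int_0^1\psi^2\,\frac{ds}s.\tag{4}$$
On polynomials vanishing at $0$, the operator $\psi\mapsto-s((1-s)\psi_s)_s$ is symmetric in $L^2(ds/s)$. It sends $s^j$ to $j^2s^j-j(j-1)s^{j-1}$. So its eigenvalues are $1,4,9,\dots$, and its first eigenfunction is $s$. Hence
$$\int_0^1(1-s)\psi_s^2\,ds\ge4\int_0^1\psi^2\,\frac{ds}s-6\Big(\int_0^1\psi\,ds\Big)^2 .$$
This extends by approximation to $C^1$ functions vanishing at $0$, and then to $\mathcal E$.

Since $4n\ge n+3$, expression (4) is nonnegative on the hyperplane $\{\int_0^1\psi\,ds=0\}$. The other terms in (3) are nonnegative, and all vanish only if $\zeta=\psi=0$. So $Q$ is positive definite on a hyperplane.

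Suppose $T\ne0$ is orthogonal to $\phi$ and $Q(T)\le0$. Then $Q\le0$ on the plane spanned by $T$ and $\phi$. This plane meets the hyperplane nontrivially, a contradiction. Thus $Q$ is positive definite on $\phi^\perp$.

If (b) failed, there would be $T_i\perp\phi$ with $\|\nabla T_i\|_2=1$ and $Q(T_i)\to0$. The curvature term is weakly continuous on $\mathcal E$, by (2), Rellich's theorem and $|\mathrm{Rm}|=o(r^{-2})$. A weak limit $T\perp\phi$ would have $2\int\langle\mathring RT,T\rangle=1$ and $Q(T)\le0$, which is impossible.

*(c)* Replacing $(\psi,\zeta)$ by $(|\psi|,|\zeta|)$ preserves the $L^2$ norm and does not increase (3). The new tensor is locally Lipschitz because $\zeta(1)=0$. So we may take $\psi,\zeta\ge0$ for $\phi$. We have $\psi\not\equiv0$ because $Q(\phi)<0$. The function $\psi$ is smooth on $M$ and satisfies
$$-\Delta\psi+\big[(n+3)(fr^{-2}-n\mu)+k^2\big]\psi=fr^{-2}\zeta\ge0 .$$
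By the strong maximum principle $\psi>0$ on all of $M$. Hence $c_0=-2\psi(1)\ne0$. ∎

For a tensor $F$ on $M\times Y$ we write
$$\Pi F(y)=\int_M\langle F(\cdot,y),\phi\rangle .$$
Then $\Pi\mathcal L=(-\Delta_y-k^2)\Pi$ and $\mathcal L(u\phi)=\phi\,(-\Delta_y-k^2)u$.

We record two standard estimates. First, invariant tensors on $M$ satisfy
$$\sup r^{(n+1)/2}|T|\lesssim\|T\|_{H^{n+3}},\qquad \sup r^{n/2}|T|\lesssim\|T/r\|_2+\|\nabla T\|_{H^{n+3}}.\tag{5}$$
The first bound is the local Sobolev inequality, summed over about $r^{n+1}$ disjoint congruent balls. For the second, integrate $\partial_r|T|$ from infinity when $r\ge2$, and use the Sobolev inequality when $r\le2$.

Second, $\nabla^*\nabla(\nabla e)=\nabla\mathcal Le+\mathrm{Rm}*\nabla e+\nabla\mathrm{Rm}*e$. For concentric balls $B\Subset B'$ of fixed small radii, interior regularity therefore gives
$$\|\nabla e\|_{H^{j+1}(B)}\lesssim\|\mathcal Le\|_{H^j(B')}+\|\nabla e\|_{L^2(B')}+\|e/r\|_{L^2(B')},\tag{6}$$
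uniformly in the centre.

## 3. The gauge-fixed equation

Let $g=\bar g+h$ and $W^a=g^{bc}(\Gamma^a_{bc}(g)-\Gamma^a_{bc}(\bar g))$. As in [16], we solve the Einstein–DeTurck equation $2\,\mathrm{Ric}(g)=\mathrm{Lie}_Wg$. By the standard computation [22, Lemma 2.1], it has the form
$$\mathcal Lh=\mathcal N(h)=\sum_{j\ge2}\mathcal N_j(h),\tag{7}$$
with overall principal part $-g^{ab}\nabla_a\nabla_bh$. The series comes from the Neumann series for $g^{-1}$. Each $\mathcal N_j$ is a sum of at most $C^j$ contractions, with bounded constant coefficients, of the types
$$h^{*(j-1)}*\nabla^2h,\qquad h^{*(j-2)}*\nabla h*\nabla h,\qquad \mathrm{Rm}*h^{*j}.\tag{8}$$
We also write $\mathcal N_j$ for the associated symmetric multilinear map. The equation is equivariant under isometries of $\bar g$.

**Proposition 2.** Let $h$ be an invariant solution of (7) with sufficiently small $C^3$ norm. Suppose that $|h|\lesssim r^{-n/2}$ and that $|h|+|\nabla h|\to0$ at infinity in $M\times Y$. Then $\bar g+h$ is a static black brane.

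*Proof.* The metric is complete. By elliptic regularity $h$ has bounded derivatives of all orders and is real analytic [18].

*Ricci-flatness.* We use the argument of Figueras–Lucietti–Wiseman [9]. In this paragraph all operators and norms are those of $g$. The Bianchi identity gives $\Delta W+\mathrm{Ric}(W)=0$, and hence
$$\Delta|W|^2+W(|W|^2)=2|\nabla W|^2\ge0 .$$
Since $|W|\to0$ at infinity, the strong maximum principle gives $W=0$. So $\mathrm{Ric}(g)=0$.

*Decay of $h$.* Put $\mathcal D=g^{ab}\nabla_a\nabla_b$, so that $|\mathcal Dh|\le C(|\nabla h|^2+r^{-n-2}|h|)$. Where $h\neq0$,
$$\mathcal D|h|\ge-|\mathcal Dh|,\qquad \mathcal D|h|^2\ge|\nabla h|^2-2|h||\mathcal Dh| .$$
If $4C|h|\le1$, the function $v=|h|+2C|h|^2$ therefore satisfies $(\mathcal D+2Cr^{-n-2})v\ge0$ where it is positive.

By (1), $\mathcal Dr^{-a}=(a(a-n)+O(r^{-1/2}))r^{-a-2}$. So there is $r_0$ such that, for every $\eta>0$,
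$$b_\eta=r^{-n}-r^{-n-1/4}+\eta r^{-1/4}$$
is a positive strict supersolution on $\{r\ge r_0\}$. The ratio $v/b_\eta$ tends to zero at infinity and has no positive interior maximum. It is thus bounded by its supremum on $\{r=r_0\}$. Letting $\eta\to0$ gives $|h|\lesssim r^{-n}$.

*Decay of derivatives.* Lift to the universal cover of $\{r>2\}$, and for large $r$ rescale a ball of radius $r/2$ to a unit ball $B_1$. The rescaled backgrounds have uniformly bounded geometry, and the equation is scale invariant. For a cutoff $\vartheta$ and $q>D$, the Gagliardo–Nirenberg inequality gives
$$\|\vartheta\nabla h\|_{2q}^2\lesssim\|h\|_\infty\big(\|\vartheta^2\nabla^2h\|_q+\|h\|_\infty\big).$$
As $\|h\|_\infty$ is small, the quadratic gradient term can be absorbed in the interior $W^{2,q}$ estimate. Schauder estimates then give $\|h\|_{C^j(B_{1/2})}\le C_j\|h\|_{C^0(B_1)}$. Scaling back yields $|\nabla^jh|\lesssim r^{-n-j}$. ∎

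## 4. The Helmholtz equation with a quadratic source

In Sections 4 and 5 we assume $p\ge3$ and fix
$$m=4D,\qquad\delta=\tfrac14,\qquad\sigma=\tfrac58 .$$
Let $\Omega_{ij}=y_i\partial_j-y_j\partial_i$, and let $\Omega^\alpha$ denote a product of $|\alpha|$ such fields. The *spectrum* of a function is the support of its Fourier transform. Put
$$\mathcal A=\{0.9k\le|\xi|\le1.1k\},\qquad \mathcal A_1=\{0.8k\le|\xi|\le1.2k\}.$$
Choose Fourier multipliers $P,P_1$ with smooth real radial symbols. The symbol of $P$ is supported in $\mathcal A$ and equals $1$ near $|\xi|=k$. That of $P_1$ is supported in $\mathcal A_1$ and equals $1$ near $\mathcal A$.

A multiplier with symbol in $C_c^\infty$ is convolution with a Schwartz function. It is bounded on all polynomially weighted $L^2$ and $L^\infty$ spaces, and it commutes with $\Omega_{ij}$ if it is radial. In particular, for functions with spectrum in $\mathcal A_1$, derivatives are bounded operators in these norms.

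Define
$$\|u\|_S^2=\int_{\mathbb R^p}\langle y\rangle^{-2\sigma}|u|^2+\langle y\rangle^{-3}\sum_{i<j}|\Omega_{ij}u|^2 .$$
Let $u_\ell$ be the component of $u$ in spherical harmonics of degree $\ell$, and let $\lambda_\ell=\ell(\ell+p-2)$. This norm and its dual are
$$\|u\|_S^2=\sum_\ell\|\nu_\ell u_\ell\|_2^2,\qquad\|F\|_{S^*}^2=\sum_\ell\|\nu_\ell^{-1}F_\ell\|_2^2,\qquad \nu_\ell^2=\langle y\rangle^{-2\sigma}+\lambda_\ell\langle y\rangle^{-3}.$$
Consequently
$$\|F\|_{S^*}\le\|\langle y\rangle^\sigma F\|_2\lesssim\sum_{|\alpha|\le1}\|\Omega^\alpha F\|_{S^*}.\tag{9}$$

Let $\mathcal U$ be the Banach space of real functions with spectrum in $\mathcal A$ and finite norm
$$\|u\|_{\mathcal U}=\sum_{|\alpha|\le m}\|\Omega^\alpha u\|_S+\sum_{|\alpha|\le3D}\|\langle y\rangle^{(p-1)/2}\Omega^\alpha u\|_\infty .$$
It contains every Herglotz wave $w$, because $\Omega^\alpha w$ is again a Herglotz wave and $\sigma>1/2$.

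Finally, set
$$\mathcal R=P\,\mathrm{Re}(-\Delta-k^2-i0)^{-1}P_1,\qquad\text{so that}\qquad(-\Delta-k^2)\mathcal R=P .$$

**Lemma 3.** $\ \|\mathcal RF\|_{\mathcal U}\lesssim\sum_{|\alpha|\le m}\|\Omega^\alpha P_1F\|_{S^*}$.

*Proof.* Let $\|z\|_{B^*}^2=\sup_{R\ge1}R^{-1}\int_{|y|<R}|z|^2$, and let $B$ be the usual predual. The Agmon–Hörmander theorem [1] states that $(-\Delta-k^2\mp i0)^{-1}:B\to B^*$ is bounded.

We claim that, uniformly in $\ell$,
$$\|P_1z\|_S\lesssim\|z\|_{B^*}\qquad\text{if }z=z_\ell.\tag{10}$$
Put $u=P_1z$. The $B^*$ norms of $u$, $\nabla u$ and $\nabla^2u$ are $\lesssim\|z\|_{B^*}$. The first term of the $S$ norm is controlled because $\sigma>1/2$. For $\ell\ge1$, a dyadic decomposition gives
$$\lambda_\ell\int_{|y|\ge\ell}\langle y\rangle^{-3}|u|^2\lesssim\ell^2\sum_{2^j\ge\ell/2}2^{-2j}\|z\|_{B^*}^2\lesssim\|z\|_{B^*}^2 .$$
In the remaining region use $\lambda_\ell|u|=|\sum\Omega_{ij}^2u|\lesssim\langle y\rangle^2(|\nabla u|+|\nabla^2u|)$. This gives
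$$\lambda_\ell\int_{|y|\le\ell}\langle y\rangle^{-3}|u|^2\lesssim\ell^{-2}\int_{|y|\le\ell}\langle y\rangle\big(|\nabla u|^2+|\nabla^2u|^2\big)\lesssim\|z\|_{B^*}^2 ,$$
and (10) follows.

By duality, $\|P_1F_\ell\|_B\lesssim\|F_\ell\|_{S^*}$. Now $\mathcal R=P_1\mathcal RP_1P_1$, and $\mathcal R$ preserves the degree. Summing squares over $\ell$ gives
$$\|\mathcal RF\|_S\lesssim\|P_1F\|_{S^*}.\tag{11}$$
Commuting with $\Omega^\alpha$ bounds the first sum in $\|\mathcal RF\|_{\mathcal U}$.

For the second sum let $u=\mathcal RF$, and let $U(s)=s^{(p-1)/2}u(s\,\cdot)\in L^2(S^{p-1})$. Then
$$U''+k^2U=-s^{(p-1)/2}(PF)(s\,\cdot)-s^{-2}\Big(\Delta_{S^{p-1}}-\tfrac{(p-1)(p-3)}4\Big)U .$$
Since $\frac12<\sigma<\frac32$, Cauchy–Schwarz bounds the $L^1([1,\infty);L^2(S^{p-1}))$ norm of the right side by a multiple of
$$\|\langle y\rangle^\sigma PF\|_2+\sum_{|\alpha|\le2}\|\langle y\rangle^{-\sigma}\Omega^\alpha u\|_2\lesssim\sum_{|\alpha|\le2}\|\Omega^\alpha P_1F\|_{S^*}.$$
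Here we used (9) and (11). The $C^1$ norm of $u$ on the closed unit ball obeys the same bound, because $u$ has spectrum in $\mathcal A$. Duhamel's formula now bounds $\sup_{s\ge1}\|U(s)\|_{L^2}$.

Apply this to $\Omega^\alpha F$ for $|\alpha|\le3D+p$, and use the Sobolev inequality on the sphere. This is allowed because $3D+p+2\le m$. ∎

**Lemma 4.** For $u,v\in\mathcal U$,
$$\sum_{|\alpha|\le m}\|\Omega^\alpha P_1(uv)\|_{S^*}\lesssim\|u\|_{\mathcal U}\|v\|_{\mathcal U}.$$

*Proof.* Put $[v]=\sum_{|\alpha|\le1}\|\langle y\rangle\Omega^\alpha v\|_\infty$. In each term of the Leibniz expansion, one factor receives at most $2D$ rotations. Since $p\ge3$, the quantity $[\,\cdot\,]$ of that factor is controlled by its $\mathcal U$ norm. By duality it suffices to prove
$$\Big|\int uvz\Big|\lesssim\|u\|_S\,[v]\,\|z\|_S\tag{12}$$
when $u,v,z$ have spectrum in $\mathcal A_1$ and $z$ is a Schwartz function.

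*Step 1: a null form.* Let $A(v)=(\Delta v)I-\nabla^2v$ and
$$\mathcal T(u,v,z)=\int A(v)(\nabla u,\nabla z).$$
We have $(A(v)y)_i=\sum_j\Omega_{ij}\partial_jv$. So for $|y|\ge1$,
$$|A(v)|\lesssim\langle y\rangle^{-1}[v],\qquad \big|A(v)\tfrac y{|y|}\big|\lesssim\langle y\rangle^{-2}[v].$$
Split $\nabla u$ and $\nabla z$ into radial and tangential parts. The tangential part of $\nabla u$ has length $|y|^{-1}|\Omega u|$, where $|\Omega u|^2=\sum_{i<j}|\Omega_{ij}u|^2$. As $A(v)$ is symmetric,
$$|A(v)(\nabla u,\nabla z)|\lesssim[v]\big(\langle y\rangle^{-2}|\nabla u||\nabla z|+\langle y\rangle^{-3}|\Omega u||\Omega z|\big).$$
This also holds trivially for $|y|\le1$. Since $\sigma\le1$, we obtain
$$|\mathcal T(u,v,z)|\lesssim\|u\|_S\,[v]\,\|z\|_S.\tag{13}$$

*Step 2: the product is a superposition of null forms.* If $u,v,z$ have frequencies $\xi,\eta,-\xi-\eta$, the symbol of $\mathcal T$ is $-(|\xi|^2|\eta|^2-(\xi\cdot\eta)^2)$. By Heron's formula this equals $-\Theta(|\xi|^2,|\eta|^2,|\xi+\eta|^2)$, where
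$$4\Theta(a,b,c)=2(ab+bc+ca)-a^2-b^2-c^2 .$$
Any three lengths in $[0.8k,1.2k]$ form a nondegenerate triangle. So $\Theta>0$ on the cube $[(0.8k)^2,(1.2k)^2]^3$. Near this cube we may therefore write
$$-\frac1{\Theta(a,b,c)}=\int_{\mathbb R^3}\Phi(t)\,e^{i(t_1a+t_2b+t_3c)}dt$$
with $\Phi$ a Schwartz function. It follows that
$$\int uvz=\int_{\mathbb R^3}\Phi(t)\,\mathcal T\big(e^{-it_1\Delta}u,\ e^{-it_2\Delta}v,\ e^{-it_3\Delta}z\big)\,dt .$$
On functions with spectrum in $\mathcal A_1$, the operator $e^{-it\Delta}$ acts as a radial multiplier with compactly supported symbol. Its norm for $\|\cdot\|_S$ and for $[\,\cdot\,]$ grows at most polynomially in $t$. So (13) implies (12). ∎

## 5. Construction of the branes

We look for $h=u\phi+e$, where $u\in\mathcal U$ and $e$ decays slightly faster in $y$.

Let the fields $\Omega_{ij}$ act on tensors by Lie derivative. They commute with $\nabla$, $\mathcal L$, $\Pi$ and contractions, and they annihilate $\phi$ and $\mathrm{Rm}$. Put
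$$|T|_j=\sum_{i+|\alpha|\le j}|\nabla^i\Omega^\alpha T|,\qquad\omega=r^{-1}+\langle y\rangle^{-1}.$$
Define Banach spaces $\mathcal X,\mathcal Y$ of invariant symmetric 2-tensors on $M\times\mathbb R^p$ by the norms
$$\|e\|_{\mathcal X}=\big\|\langle y\rangle^\delta\big(\omega|e|_m+|\nabla e|_m+|\nabla^2e|_m\big)\big\|_2,\qquad\|F\|_{\mathcal Y}=\big\|\langle y\rangle^\delta\omega^{-1}|F|_m\big\|_2 .$$

For a Hilbert-space-valued function $Z$ on $\mathbb R^p$, the Sobolev inequality on $[s,s+1]\times S^{p-1}$ and on the unit ball gives
$$\langle y\rangle^{(p-1)/2+\delta}\|Z(y)\|\lesssim\sum_{i+|\alpha|\le p}\|\langle y\rangle^\delta\nabla_y^i\Omega^\alpha Z\|_2 .$$
Lie derivatives and componentwise derivatives along $\Omega_{ij}$ differ by constant matrices, so either may be used here. Combining this with (5) costs $D$ derivatives in total, and yields
$$r^{n/2}|e|_{3D}+r^{(n+1)/2}\big(|\nabla e|_{3D}+|\nabla^2e|_{3D}\big)\lesssim\langle y\rangle^{-(p-1)/2-\delta}\|e\|_{\mathcal X}.\tag{14}$$

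**Lemma 5.** There is a bounded linear map $E:\mathcal Y\to\mathcal X$ with $\mathcal LEF=F-\phi\,P\Pi F$.

*Proof.* Write $F=\phi\,\Pi F+F^\perp$. Both parts are bounded in $\mathcal Y$, since $\frac12\le\omega^{-1}\le r$ and $\phi$ decays exponentially.

For the first part take $\phi\,(1-P)(-\Delta_y-k^2)^{-1}\Pi F$. This multiplier has a smooth radial symbol of order $-2$. It gains two derivatives in weighted Sobolev spaces and commutes with rotations, which gives the required bound.

For $F^\perp$, let $\mathcal V^\perp$ be the space of invariant tensors $v$ with $\nabla v,\,\omega v\in L^2$ and $\Pi v=0$. Hardy's inequality in $\mathbb R^p$ gives $\|v/|y|\|_2\le2\|\nabla_yv\|_2$. Together with (2), this gives $\|\omega v\|_2\lesssim\|\nabla v\|_2$.

Put $\Lambda=\langle y\rangle^\delta$. The bilinear form of $\Lambda\mathcal L\Lambda^{-1}$ is bounded on $\mathcal V^\perp$. By Proposition 1(b), its diagonal value satisfies
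$$\int Q(v(\cdot,y))\,dy+\|\nabla_yv\|_2^2-\big\||\nabla\log\Lambda|\,v\big\|_2^2\ \ge\ c\|\nabla_Mv\|_2^2+(1-4\delta^2)\|\nabla_yv\|_2^2 .$$
The Lax–Milgram theorem gives a unique $v\in\mathcal V^\perp$ solving $\Lambda\mathcal L\Lambda^{-1}v=\Lambda F^\perp$ against test tensors in $\mathcal V^\perp$. Both sides annihilate test tensors of the form $a(y)\phi$. After averaging over $G$, the equation therefore holds against all test tensors.

So $e=\Lambda^{-1}v$ solves $\mathcal Le=F^\perp$, with
$$\|\Lambda(\omega|e|+|\nabla e|)\|_2\lesssim\|\Lambda\omega^{-1}F^\perp\|_2 .$$
By uniqueness this solution operator commutes with $O(p)$. Difference quotients give the same estimate for $\Omega^\alpha e$ in terms of $\Omega^\alpha F^\perp$. Summing (6) with the weight $\Lambda$ over a uniform cover bounds the remaining derivatives. ∎

**Lemma 6.** The map
$$(u,e)\mapsto\big(\mathcal R\Pi\mathcal N(u\phi+e),\ E\mathcal N(u\phi+e)\big)$$
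is analytic from a neighbourhood of $0$ in $\mathcal U\times\mathcal X$ to $\mathcal U\times\mathcal X$, and it vanishes to second order at $0$.

*Proof.* Consider $\mathcal N_j(h_1,\dots,h_j)$, where each $h_i$ is either a *wave* $u_i\phi$ with $\|u_i\|_{\mathcal U}\le1$ or a *remainder* $e_i$ with $\|e_i\|_{\mathcal X}\le1$. It suffices to prove
$$\|\mathcal N_j\|_{\mathcal Y}\le C^j,\qquad\|\mathcal R\Pi\mathcal N_j\|_{\mathcal U}\le C^j.\tag{15}$$

Apply at most $m$ derivatives $\nabla$ or $\Omega$ to a term in (8). This produces at most $(j+1)^m$ products. In each, call one factor $h_i$ that receives the most new derivatives *high*, and call the other $h_i$ *low*.

A low factor receives at most $2D$ new derivatives. By (14), the decay of $\phi$, and $p\ge3$:

- every low factor is $O(\langle y\rangle^{-1})$, hence $O(\omega)$;
- a low remainder is $O(\langle y\rangle^{-1-\delta})$;
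- a low factor carrying at least one $\nabla$ is $O(r^{-1}\langle y\rangle^{-1})$, hence $O(\omega^2)$.

*The $\mathcal Y$ bound.* We must bound $\langle y\rangle^\delta\omega^{-1}$ times the product in $L^2$. Denote the high factor by $Z$. There are three cases.

- $Z$ is a wave. Then $r\langle y\rangle^{-\sigma}Z$ is bounded in $L^2$. Use $\omega^{-1}\le r$, one low factor, and $\delta+\sigma\le1$.
- $Z$ is a remainder carrying a $\nabla$. Then $\langle y\rangle^\delta Z$ is bounded in $L^2$, and one low factor cancels $\omega^{-1}$.
- $Z$ is a remainder carrying no $\nabla$. Then $\langle y\rangle^\delta\omega Z$ is bounded in $L^2$. By (8), either a low factor carries a $\nabla$, or there is a curvature factor as well as a low factor. In both cases the rest of the product is $O(\omega^2)$.

*The $\mathcal U$ bound, except for two waves.* Assume that $j\ge3$ or that some $h_i$ is a remainder. By Lemma 3, (9) and the decay of $\phi$, it suffices to bound $r^{-1}\langle y\rangle^\sigma$ times the product in $L^2$.

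If $Z$ is a remainder, then $r^{-1}Z$ is bounded in $L^2$, and one low factor absorbs $\langle y\rangle^\sigma$. If $Z$ is a wave, there is a low remainder or there are two low factors. They contribute $O(\langle y\rangle^{-1-\delta})=O(\langle y\rangle^{-2\sigma})$, which is enough.

*Two waves.* The expression $\Pi\mathcal N_2(u\phi)$ is quadratic in $u$, has constant coefficients, contains at most two derivatives, and is $O(p)$-equivariant. It is therefore a linear combination of
$$u^2,\qquad u\Delta u,\qquad|\nabla u|^2=\tfrac12\Delta(u^2)-u\Delta u .$$
The operator $\Delta$ is bounded on $\mathcal U$ and commutes with $\mathcal R$. So Lemmas 3 and 4 give (15) in this last case. ∎

**Proof of Theorem B(1).** By Lemma 6 and the inverse function theorem, for small $w\in\mathcal U$ the system
$$u=w+\mathcal R\Pi\mathcal N(u\phi+e),\qquad e=E\mathcal N(u\phi+e)$$
has a unique small solution. It depends analytically on $w$, and
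$$\|u-w\|_{\mathcal U}+\|e\|_{\mathcal X}\lesssim\|w\|_{\mathcal U}^2.\tag{16}$$
If $w$ is a Herglotz wave, then $h=u\phi+e$ satisfies
$$\mathcal Lh=\phi\,P\Pi\mathcal N(h)+\big(\mathcal N(h)-\phi\,P\Pi\mathcal N(h)\big)=\mathcal N(h).$$
Replace $w$ by $\varepsilon w$. The stated estimate follows from (14), (16) and the definition of $\mathcal U$. By Proposition 2, $g_{\varepsilon w}=\bar g+h$ is a static black brane. ∎

## 6. Construction of the strings

Let $p=1$ and $m=4D$. The Helmholtz solution is now $\cos ky$. It does not decay, so we must let the period vary.

Put $z=\kappa y$, and regard $h$ as a section of the fixed bundle $S^2(T^*M\oplus\mathbb R)$ over $M\times(\mathbb R/2\pi\mathbb Z)$. Equation (7) becomes
$$\mathcal L_\kappa h=\mathcal N_\kappa(h),\qquad\mathcal L_\kappa=L-\kappa^2\partial_z^2,$$
which depends polynomially on $\kappa$. We consider only tensors invariant under $G$ and under the reflection $y\mapsto-y$.

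Let $\mathcal V$ be the space of such tensors with $\nabla h,\,h/r\in L^2$. By (2) it is a Hilbert space with norm $\|\nabla h\|_2$. Put
$$\mathcal X_0=\{h\in\mathcal V:\nabla h\in H^{m+1}\},\qquad\mathcal Y_0=\mathcal V^*\cap H^m .$$
By (5) and the Sobolev inequality in $z$,
$$r^{n/2}|h|+r^{(n+1)/2}|\nabla^ih|\lesssim\|h\|_{\mathcal X_0},\qquad1\le i\le3D.\tag{17}$$

*The nonlinearity.* Each term of (8) is bounded in $H^m$. To see this, put the most differentiated factor in $L^2$ and bound the others by (17). If no factor $h$ is differentiated, put the curvature factor times one $h$ in $L^2$.

Each term is also bounded in $\mathcal V^*$. This space contains first derivatives of $L^2$ tensors and, by (2), every $F$ with $rF\in L^2$. The latter covers the second and third types in (8), because $r|\nabla h|$ and $r^2|\mathrm{Rm}|$ are bounded. A term of the first type is a first derivative of the $L^2$ tensor $h^{*(j-1)}*\nabla h$, plus terms of the second type.

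These bounds are multilinear, with constants $C^j$. So $(\kappa,h)\mapsto\mathcal L_\kappa h-\mathcal N_\kappa(h)$ is analytic from a neighbourhood of $(k,0)$ in $\mathbb R\times\mathcal X_0$ to $\mathcal Y_0$. It vanishes at $h=0$.

*The linearization.* The projection $h\mapsto\phi\,\Pi h$ is bounded on both spaces and commutes with $\mathcal L_\kappa$. On its kernel $\mathcal L_\kappa$ is an isomorphism, by Proposition 1(b), Lax–Milgram and (6). On its range $\mathcal L_\kappa$ is the operator $-\kappa^2\partial_z^2-k^2:H^{m+2}\to H^m$ on even functions of $z$.

Therefore
$$\ker\mathcal L_k=\mathbb R\,\phi\cos z,\qquad\operatorname{ran}\mathcal L_k=\Big\{F:\int\Pi F\,\cos z\,dz=0\Big\},$$
and $\partial_\kappa\mathcal L_\kappa|_{\kappa=k}(\phi\cos z)=2k\,\phi\cos z$ is not in the range.

These are the hypotheses of the Crandall–Rabinowitz theorem [5]. It gives a smooth curve $(\kappa(\varepsilon),h_\varepsilon)$ of solutions, containing all nontrivial solutions near $(k,0)$, with
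$$h_\varepsilon=\varepsilon\phi\cos z+O(\varepsilon^2)\quad\text{in }\mathcal X_0 .$$
Here we take $\varepsilon$ to be the coefficient of $\cos z$ in $\Pi h_\varepsilon$. The translation $z\mapsto z+\pi$ reverses its sign, so $\kappa$ is even.

By (17) and Proposition 2, $g_\varepsilon=\bar g+h_\varepsilon$ is a black string. By Proposition 1(c),
$$\varrho^2=1+c_0\varepsilon\cos\kappa y+O(\varepsilon^2),$$
which is not constant for small $\varepsilon\neq0$. This proves Theorem A, apart from the statement on Killing fields, which is proved below.

## 7. Geometry of the solutions

We first show that the horizon radius is an isometry invariant.

**Lemma 7.** Let $g,g'$ be invariant metrics on $M\times Y$ that are sufficiently close to $\bar g$ in $C^5$. Every isometry $\Psi$ from $g$ to $g'$ preserves $\mathcal H$ and induces an isometry $(Y,\gamma)\to(Y,\gamma')$ carrying $\varrho$ to $\varrho'$. If $g=g'$ and the induced map is the identity, then $\Psi\in G$.

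*Proof.* Let $K_g=|\mathrm{Rm}(g)|_g^2$. We have $K_{\bar g}=K_0r^{-2n-4}$ with $K_0>0$. Along $\mathcal H$ its Hessian is negative definite on the normal plane and zero on $T\mathcal H$.

On a fixed thin tube around $\mathcal H$, the two lowest eigenvalues of $\mathrm{Hess}_gK_g$ are therefore separated from the others. Let $Z_g$ be the projection of $\mathrm{grad}_gK_g$ onto the corresponding plane. By $O(2)$-invariance, along $\mathcal H$ this plane is normal and the gradient is tangent. So $Z_g=0$ on $\mathcal H$.

The field $Z_g-Z_{\bar g}$ is $C^1$-small and vanishes on $\mathcal H$, while $|Z_{\bar g}|\gtrsim\operatorname{dist}(\cdot,\mathcal H)$ in the tube. So $Z_g$ has no other zeros there. For a fixed $K_1$ slightly below $K_0$ we obtain the intrinsic description
$$\mathcal H=\{K_g>K_1,\ Z_g=0\}.$$
Thus $\Psi$ preserves $\mathcal H$.

By symmetry, the Ricci tensor of $\mathcal H$ is block diagonal for $TS^{n+1}\oplus TY$. Its eigenvalues are near $n$ on the first block and near $0$ on the second. So $\Psi|_{\mathcal H}$ preserves both distributions and is a product map. It takes round spheres isometrically to round spheres. Hence it matches the radii, its first factor lies in $O(n+2)$, and its second factor is an isometry of $Y$.

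If $g=g'$ and the second factor is the identity, then $\Psi$ agrees to first order at a point of $\mathcal H$ with an element of $G$. It therefore equals that element. ∎

**End of the proof of Theorem A.** Killing fields of a complete metric are complete. The flow of one induces a one-parameter group of isometries of the circle $(Y,\gamma)$ preserving the nonconstant function $\varrho$. That group is trivial. By Lemma 7 the flow lies in $G$. ∎

For the branes $g_{\varepsilon w}$, put
$$a_{\varepsilon,w}=\frac{\varrho^2-1}{c_0\varepsilon}.$$
By (14), (16) and Proposition 1(c), this extends analytically to $\varepsilon=0$, with $a_{0,w}=w$. It takes values in the space of $C^5$ functions on $\mathbb R^p$ that tend to zero at infinity with their derivatives. The metric $\gamma$ also depends analytically on the parameters in $C^5$, and is Euclidean at $\varepsilon=0$.

**Proof of Theorem B(2).** Enciso and Peralta-Salas [8, Theorem 2.2 and its proof] show the following for $p\ge3$. There is a finite Fourier–Bessel sum $w$ solving $\Delta w+w=0$ on $\mathbb R^p$ whose zero set has a component isotopic to $\Sigma$, on which $\nabla w\ne0$.

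After a dilation, $w$ is a Herglotz wave with wavenumber $k$. A compact regular component of a zero set persists, up to isotopy, under $C^1$-small perturbations. Since $\{\varrho=1\}=\{a_{\varepsilon,w}=0\}$ and $a_{\varepsilon,w}\to w$ in $C^1$, the claim follows. ∎

**Proof of Theorem B(3).** For each homogeneous harmonic polynomial $H$ there is a Fourier–Bessel mode $w_H=H(y)(1+O(|y|^2))$, which is a Herglotz wave. The radial mode $w_1$ has a unique, nondegenerate, global maximum at $0$. Take
$$H_2=\sum_i b_iy_i^2,\qquad H_3=\sum_i(y_i^3-3y_iy_{i+1}^2),$$
where the $b_i$ are distinct with sum zero and the indices are cyclic.

For small $s>0$, the wave $v_0=w_1+s(w_{H_2}+w_{H_3})$ has three properties:

- its unique global maximum is at $0$;
- its Hessian there is diagonal, with distinct negative eigenvalues;
- $\partial_i^3v_0(0)>0$ for every $i$.

Choose linearly independent modes $v_1,\dots,v_q$ of degree at least $4$. Choose points $y^{(1)},\dots,y^{(q)}$ such that the matrix $(v_j(y^{(l)}))$ is invertible. For $t$ in a small closed ball of $\mathbb R^q$, the wave $w^t=v_0+\sum t_jv_j$ has the same three properties.

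For small $\varepsilon$, the function $a=a_{\varepsilon,w^t}$ then has a unique global maximum $y_*$. Its $\gamma$-Hessian there has distinct eigenvalues. Let $E_1,\dots,E_p$ be the orthonormal eigenframe, ordered by eigenvalue as for $v_0$, with signs fixed by $\nabla_\gamma^3a(E_i,E_i,E_i)>0$. Define
$$J_l(\varepsilon,t)=a\Big(\exp^\gamma_{y_*}\sum_iy_i^{(l)}E_i\Big),\qquad l=1,\dots,q .$$
The map $J$ is $C^1$, and $J(0,t)=(w^t(y^{(l)}))_l$ is an invertible affine function of $t$. So $J(\varepsilon,\cdot)$ is injective on the ball for small $\varepsilon$.

Fix such an $\varepsilon\ne0$. The point $y_*$, the frame and $J$ are determined by $(\gamma,\varrho)$. By Lemma 7, isometric members of the family $g_{\varepsilon w^t}$ have equal $J$, and hence equal $t$.

A self-isometry induces an isometry of $(\mathbb R^p,\gamma)$ fixing $y_*$ and the frame. This induced map is the identity, so the self-isometry lies in $G$ by Lemma 7. ∎

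**Scope.** All the solutions constructed here are close to the uniform brane. We make no claim about their dynamical stability or about the global continuation of the string branch. For $p=2$, Theorem A gives non-uniform periodic branes, but the analogue of Theorem B is not proved here.
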